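\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\tR}{\widetilde{\mathbb R}}
\newcommand{\tC}{\widetilde{\mathbb C}}
\newcommand{\tH}{\widetilde H}
\newcommand{\tku}{\widetilde{ku}}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sV}{\mathsf V}
\newcommand{\spinc}{\mathfrak s}
\newcommand{\SpinC}{\mathrm{Spin}^c}
\newcommand{\HFred}{HF_{\mathrm{red}}}
\newcommand{\CFK}{CFK^\infty}
\newcommand{\Pin}{\mathrm{Pin}(2)}
\newcommand{\Arf}{\mathrm{Arf}}

\title{Topologically slice links in spin four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

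\begin{document}

\begin{abstract}
Every link with $k$ components is smoothly slice in $\#^k(S^2\times S^2)$.
We show that this fails for $k+1$ components, even among links which are
topologically slice in the four-ball. More generally, we construct
topologically slice links with $n$ components which require surfaces of
arbitrarily large genus in all closed, smooth, spin four-manifolds with
$H_1=0$ and $b_2<2n$. No condition is placed on the homology classes of
the surfaces. The obstruction comes from the absolute grading on Heegaard
Floer homology, combined with an Adams filtration argument in connective
$K$-theory.
\end{abstract}

\maketitle

\section{Introduction}

This paper has a homotopy-theoretic half and a four-dimensional half. The
former occupies Sections~\ref{sec:Prelim} and~\ref{sec:Maps}, and it
estimates the correction term of a three-manifold bounding a spin
four-manifold. In Section~\ref{sec:Char} we turn this estimate into a
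constraint on characteristic surfaces bounded by knots. In
Section~\ref{sec:Links} we deduce our results on links, which we now
describe.

\subsection{Slice links in four-manifolds}

Let $X$ be a closed, connected, oriented, smooth four-manifold. Write
$X=B^4\cup X^\circ$, and regard links as lying in $S^3=\partial B^4$. The
\emph{$X$-genus} $g_X(L)$ of a link $L$ is the least total genus of a
collection of disjoint, connected, oriented, smoothly embedded surfaces in
$X^\circ$, one bounded by each component of $L$. It is infinite if there is
no such collection. The link is \emph{slice in $X$} if $g_X(L)=0$.

Norman~\cite{Norman} and Suzuki~\cite{Suzuki} showed that all knots are
slice in $S^2\times S^2$, and the same argument slices every $k$-component
link in $\#^k(S^2\times S^2)$. Miyazaki and Yasuhara~\cite{MY} found a
two-component link which is not slice in $S^2\times S^2$. Marengon and
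McDonald~\cite{MM} recently gave another proof, and explained how such links
might be used to detect exotic structures. These examples rely on the
non-vanishing of classical invariants of the link. One is led to ask whether
there is also a purely smooth obstruction: can a link which is topologically
slice in $B^4$ fail to be slice in $S^2\times S^2$, or in
$\#^k(S^2\times S^2)$, as soon as it has one component more than Norman's
argument allows? As far as we know, this was open even for $k=1$.

Let $D$ be the untwisted, positively clasped Whitehead double of the
right-handed trefoil, and let $D_m$ be the connected sum of $m$ copies of
$D$. Given a link $L$, let $L(m)$ be the result of tying $D_m$ into each of
its components. Since $D$ has trivial Alexander polynomial, it is
topologically slice~\cite{FQ}, so $L(m)$ is topologically concordant to $L$.
Let $\rho(L)$ denote the rank over $\Z/2\Z$ of the matrix of pairwise linking
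numbers of $L$, with zeros on the diagonal.

\begin{theorem}
\label{intro:Main}
There is a universal constant $c>0$ with the following property. For each
$n$-component link $L$ there is a constant $C_L$ such that
$$g_X(L(m))\geq c\,m-C_L$$
for all $m\geq 1$ and all closed, smooth, spin four-manifolds $X$ with
$H_1(X;\Z)=0$ and $b_2(X)<2n-\rho(L)$.
\end{theorem}

The case of the unlink answers the question above.

\begin{cor}
\label{intro:Sharp}
For each $k\geq 1$, the least number of components of a link which is
topologically slice in $B^4$ but not smoothly slice in $\#^k(S^2\times S^2)$
is $k+1$. Moreover, topologically slice links with $k+1$ components have
unbounded genus in this manifold.
\end{cor}

The theorem applies to all smooth structures at once. For instance, there is
a topologically slice link with two components which is slice in no homotopy
$S^2\times S^2$, and one with twelve components which is slice in no homotopy
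$K3$ surface.

\subsection{Characteristic disks}

The main difficulty is that the homology classes of the slicing surfaces are
unknown. A dimension count modulo two shows that some of the classes add up
to an even class, and in a spin manifold an even class is characteristic. We
are thus reduced to a question about characteristic surfaces bounded by a
single knot.

Let $A_0^-(K)$ be the subcomplex $\{i\leq 0,\ j\leq 0\}$ of the knot Floer
complex $\CFK(K)$ of~\cite{OSKnots,Rasmussen}, with coefficients in
$\F=\Z/2\Z$. Its homology is the sum of a copy of $\F[U]$, generated in
degree $-2V_0(K)$, and a torsion module. Let $t(K)$ be the least
\emph{positive} integer $t$ such that $U^t$ annihilates the torsion.

\begin{theorem}
\label{intro:Disks}
Let $X$ be a closed, oriented, smooth four-manifold with $H_1(X;\Z)=0$.
Suppose that a knot $K$ bounds a smooth disk in $X^\circ$ whose homology
class is characteristic and has square $N$. Then
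$$V_0(K)\leq \frac{N-\sigma(X)}{8}+4\,t(K)\,\bigl(b_2^-(X)+3\bigr).$$
\end{theorem}

When $X$ is positive definite, the inequality holds without its last term,
by the work of Ozsv\'ath and Szab\'o~\cite{OSGraded}. The usefulness of
Theorem~\ref{intro:Disks} for us is that $b_2^-(X)$ is arbitrary, and that
$V_0(D_m)$ grows linearly with $m$ while $t(D_m)$ stays bounded.

\subsection{Earlier work, and limitations}

Smooth obstructions in indefinite four-manifolds have mostly been studied for
surfaces in a prescribed homology class. For null-homologous surfaces, see
Manolescu, Marengon and Piccirillo~\cite{MMP}, and Konno, Miyazawa and
Taniguchi~\cite{KMT}. Several of their results descend from Furuta's
$10/8$ theorem~\cite{Furuta} and Manolescu's relative
version~\cite{ManolescuK}, whose boundary term is an invariant in equivariant
$K$-theory. Lin~\cite{Lin} proved inequalities for the $\Pin$-equivariant
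correction terms of spin cobordisms with $b_2^+\leq 2$.

Our proof borrows several ideas. Stoffregen~\cite{Stoffregen} used the
nilpotence of $U$ on reduced Floer homology to compare the $\Pin$-equivariant
correction terms of connected sums with the ordinary one. Evaluating
characters at $j\in\Pin$ is Bryan's approach~\cite{Bryan} to Furuta's
theorem. The principle that a composite of maps vanishing on cohomology has
high Adams filtration is classical; see~\cite{Adams,Christensen}.

We prove nothing about links in non-spin manifolds. We also do not know
whether the number of components is optimal for spin manifolds other than
$\#^k(S^2\times S^2)$; in particular, we do not decide whether every knot is
slice in $K3$. No attempt has been made to optimize constants.

\section{Preliminaries on Floer spectra and connective $K$-theory}
\label{sec:Prelim}

Here we state the results from Floer theory and from stable homotopy theory
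on which the argument depends. Cohomology and Floer homology have
coefficients in $\F$ unless we say otherwise.

\subsection{Spaces of type SWF}

Let $G=\Pin=S^1\cup jS^1\subset\HH$. It acts on $\HH$ by left multiplication,
and on $\tR$ through $G/S^1=\{\pm1\}$. Put $\tC=\tR\oplus\tR$. Both $\HH$ and
$\tC$ are complex representations. We have
$$H^*(BS^1)=\F[U],\qquad H^*(BG)=\F[\sQ,\sV]/(\sQ^3),$$
where $\sQ$ and $\sV$ are the mod two Euler classes of $\tR$ and $\HH$. The
class $\sV$ restricts to $U^2$.

For a spectrum $E$ and a pointed $G$-space $A$, write
$\widetilde E^*_G(A)=\widetilde E^*(EG_+\wedge_G A)$, and similarly for
subgroups of $G$. The one-point compactification of a representation $R$ is
denoted by $S^R$.

\begin{defn}[\cite{ManolescuPin}]
A \emph{space of type SWF at level $s$} is a pointed finite $G$-CW complex
$Z$ whose $S^1$-fixed set $Z_0$ is $G$-homotopy equivalent to $S^{s\tR}$, and
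such that $G$ acts freely on $Z-Z_0$.
\end{defn}

For such a space, $\tH^*_{S^1}(Z_0)$ is a free $\F[U]$-module on one
generator of degree $s$. By the localization theorem, the restriction map
$$\tH^*_{S^1}(Z)\longrightarrow \tH^*_{S^1}(Z_0)$$
has kernel equal to the $U$-torsion submodule, and its image is
$U^{\delta(Z)}\cdot\tH^*_{S^1}(Z_0)$ for some integer $\delta(Z)\geq0$.
Suspending by $\tR$ raises the level by one. It changes neither $\delta(Z)$
nor, apart from a degree shift, the torsion submodule.

We say that a pointed $G$-map $f\colon S^{r\tR\oplus k\HH}\to Z$ is
\emph{standard on fixed points} if, for some equivalence
$Z_0\simeq S^{s\tR}$, its restriction $S^{r\tR}\to Z_0$ is $G$-homotopic to
the map induced by a linear inclusion $r\tR\subset s\tR$.

\subsection{The invariant of a spin filling}

For a rational homology sphere $Y$ with a $\SpinC$ structure $\spinc$, the
group $HF^+(Y,\spinc)$ carries the absolute $\Q$-grading
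of~\cite{OSTriangles}. It is the sum of $\HFred(Y,\spinc)$ and a tower
$\F[U,U^{-1}]/U\F[U]$, whose lowest degree is the correction term
$d(Y,\spinc)$ of~\cite{OSGraded}. The following statement combines known
results.

\begin{theorem}
\label{thm:Input}
Let $W$ be a compact, connected, smooth, spin four-manifold with $b_1(W)=0$
whose boundary is a rational homology sphere $Y$. Let $\spinc$ be the induced
$\SpinC$ structure on $Y$. Then there are a space $Z$ of type SWF at some
level $s$, and a $G$-map $f\colon S^{r\tR\oplus k\HH}\to Z$ which is standard
on fixed points, such that:
\begin{enumerate}
\item $s-r=b_2^+(W)$;
\item $\delta(Z)-2k=\frac12 d(Y,\spinc)+\frac18\sigma(W)$;
\item the torsion submodule of $\tH^*_{S^1}(Z)$ is isomorphic, as an ungraded
$\F[U]$-module, to the dual of $\HFred(Y,\spinc)$.
\end{enumerate}
\end{theorem}

Indeed, Manolescu's Floer spectrum of $Y$ is a formal desuspension
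$\Sigma^{-s\tR}\Sigma^{-\nu\HH}Z$, with $\nu\in\Q$, of a space of type SWF at
level $s$. After enough suspensions, the relative Bauer--Furuta invariant of
$W$ is a map $f$ as above, with $s-r=b_2^+(W)$ and $k=\nu-\sigma(W)/16$;
see~\cite{ManolescuSWF,Khandhawit,ManolescuPin,ManolescuK}. By Lidman and
Manolescu~\cite{LM}, the $S^1$-equivariant homology of the Floer spectrum is
monopole Floer homology. This is isomorphic to $HF^+(Y,\spinc)$ as an
$\F[U]$-module~\cite{KLT,CGH,Taubes}, and the absolute gradings
agree~\cite{CG,HR,Ramos}. This gives (3), and also
$2\delta(Z)-4\nu=d(Y,\spinc)$, which is (2).

\subsection{The Adams tower of $ku$}

Let $ku$ be connective complex $K$-theory, so that $\pi_*ku=\Z[\beta]$ with
$\beta$ of degree two. Complex bundles have Thom classes in $ku$-cohomology,
and we write $e(\cdot)$ for the corresponding Euler classes.

\begin{lemma}
\label{lemma:Tower}
There is a tower of spectra $\dots\to E_2\to E_1\to E_0=ku$ with the
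following properties.
\begin{enumerate}
\item $E_{\ell+1}$ is the fiber of a map
$E_\ell\to\bigvee_{i=0}^{\ell}\Sigma^{2i}H\F$.
\item For $i\geq 0$, the map
$2^{\max(\ell-i,0)}\beta^i\colon\Sigma^{2i}ku\to ku$ lifts to a map
$\phi_{\ell,i}\colon\Sigma^{2i}ku\to E_\ell$.
\item The group $\pi_{2i}E_\ell$, for $i\geq0$, is infinite cyclic, generated
by the image of the unit under $\phi_{\ell,i}$. All other homotopy groups of
$E_\ell$ vanish.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the minimal mod two Adams resolution of $ku$. The $E_2$ term of the
Adams spectral sequence is $\F[h_0,v_1]$, where $h_0$ and $v_1$ have
filtration one and detect $2$ and $\beta$; see~\cite[Part III]{Adams}. The
monomials of filtration $\ell$ lie in the stems $0,2,\dots,2\ell$, one in
each, which gives (1). Multiplication by $2$ and multiplication by $\beta$
vanish on mod two cohomology. A composite of at least $\ell$ such maps
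therefore lifts to $E_\ell$, which gives (2).

For (3), we show by induction that $\pi_*E_\ell$ injects into $\pi_*ku$, with
image generated by the elements $2^{\max(\ell-i,0)}\beta^i$. For $i\leq\ell$,
the element $2^{\ell-i}\beta^i$ is detected by $h_0^{\ell-i}v_1^i$. Hence the
map in (1) is onto on homotopy groups, and $\pi_*E_{\ell+1}$ is its kernel.
This kernel has index two in the degrees $0,2,\dots,2\ell$, and is the whole
group in the other degrees.
\end{proof}

\section{Equivariant maps}
\label{sec:Maps}

The goal of this section is the following statement of Borsuk--Ulam type.

\begin{prop}
\label{prop:BU}
Let $Z$ be a space of type SWF at level $s$, and let $t\geq1$ be an integer
such that $U^t$ annihilates the torsion submodule of $\tH^*_{S^1}(Z)$. Let
$f\colon S^{r\tR\oplus k\HH}\to Z$ be a $G$-map which is standard on fixed
points. If $r$ and $s$ are even and $b=s-r$, then
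$$2k\leq\delta(Z)+b+1+3t(b+2).$$
\end{prop}

Furuta's argument would apply directly if a small multiple of the Thom class
of $Z_0$ extended over $Z$ in $K$-theory. Ordinary cohomology does not
guarantee this. We will show instead that the obstruction to extending has
high Adams filtration, and that this is enough.

We keep the notation of the proposition throughout, and abbreviate
$\delta=\delta(Z)$ and $\overline Z=Z/Z_0$. We may assume that $k\geq1$.

\subsection{The obstruction class}

\begin{lemma}
\label{lemma:Nilpotent}
If $n\geq s+2\delta$, then $\sV^{3t}$ annihilates $\tH^n_G(\overline Z)$.
\end{lemma}

\begin{proof}
Consider the exact sequence
$$\tH^{n-1}_{S^1}(Z)\to\tH^{n-1}_{S^1}(Z_0)\to\tH^n_{S^1}(\overline Z)
\to\tH^n_{S^1}(Z)\to\tH^n_{S^1}(Z_0).$$
The cokernel of the restriction to $Z_0$ is supported in degrees at most
$s+2\delta-2$. So for all $n\geq s+2\delta$, the group
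$\tH^n_{S^1}(\overline Z)$ injects into the torsion submodule of
$\tH^*_{S^1}(Z)$. It follows that $U^t$ annihilates it.

Now let $x\in\tH^n_G(\overline Z)$ with $n\geq s+2\delta$. Then $\sV^tx$
restricts to zero in $S^1$-equivariant cohomology. The Gysin sequence of the
double cover associated to $S^1\subset G$ gives $\sV^tx=\sQ x_1$, where $x_1$
has degree $n+4t-1\geq n$. In the same way $\sV^tx_1=\sQ x_2$ and
$\sV^tx_2=\sQ x_3$. Thus $\sV^{3t}x=\sQ^3x_3=0$.
\end{proof}

Since $r$ and $b$ are even, the splitting $s\tR=r\tR\oplus b\tR$ is a
splitting into sums of copies of $\tC$. Let $\tau_s\in\tku^s_G(Z_0)$ and
$\tau_r\in\tku^r_G(S^{r\tR})$ be the Thom classes, and let
$$y=\partial\tau_s\in\tku^{s+1}_G(\overline Z)$$
be the coboundary of $\tau_s$.

\begin{lemma}
\label{lemma:Lift}
Let $\ell\geq0$, and put $a=\lceil\delta/2\rceil+3t\ell$. Then the class
$e(\HH)^a\,y\in\tku_G^{s+1+4a}(\overline Z)$ lifts to $E_\ell$.
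\end{lemma}

\begin{proof}
Put $n=s+1+4a$ and $\overline Z_c=\overline Z\wedge S^{c\HH}$. The Thom
isomorphism identifies $\tH^*_G(\overline Z_c)$ with
$\tH^{*-4c}_G(\overline Z)$. Under these identifications, the inclusion
$\overline Z_c\subset\overline Z_{c+1}$ induces multiplication by $\sV$.

Let $y_a\in\tku^n_G(\overline Z_a)$ be the product of $y$ with the Thom class
of $a\HH$. For $0\leq c\leq a$, let $y_c$ be its restriction to
$\overline Z_c$. In particular, $y_0=e(\HH)^ay$.

Set $c_i=3t(\ell-i)$. We claim that $y_{c_i}$ lifts to $E_i$ for
$i=0,\dots,\ell$. For $i=0$ there is nothing to prove. Suppose that $i<\ell$
and that $\tilde y$ is a lift of $y_{c_i}$ to $E_i$. By
Lemma~\ref{lemma:Tower}(1), the obstruction to lifting $\tilde y$ to
$E_{i+1}$ lies in
$$\bigoplus_{p=0}^{i}\tH^{n+2p}_G(\overline Z_{c_i})\cong
\bigoplus_{p=0}^{i}\tH^{n+2p-4c_i}_G(\overline Z).$$
The degrees on the right are at least
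$s+1+4\lceil\delta/2\rceil>s+2\delta$. Restricting to
$\overline Z_{c_{i+1}}$ multiplies the obstruction by $\sV^{3t}$, and so
kills it, by Lemma~\ref{lemma:Nilpotent}. Thus $y_{c_{i+1}}$ lifts to
$E_{i+1}$. The case $i=\ell$ of the claim is the lemma.
\end{proof}

\subsection{A calculation on a lens space}

Let $C_4\subset G$ be the subgroup generated by $j$, and let $\lambda$ be the
character which sends $j$ to $\sqrt{-1}$. As representations of $C_4$,
$$\HH\cong\lambda\oplus\lambda^{-1},\qquad\tC\cong\lambda^2.$$
Let $\Lambda=S(k\HH)/C_4$ be the quotient of the unit sphere, a lens space of
dimension $4k-1$. Its $K$-theory is (see~\cite{Atiyah})
$$K^0(\Lambda)=\Z[\lambda]\big/\bigl(\lambda^4-1,\
(1-\lambda)^k(1-\lambda^{-1})^k\bigr).$$
Put $\pi=1-\sqrt{-1}$. In the Gaussian integers, $1+\sqrt{-1}$ is a unit
times $\pi$, and $2$ is a unit times $\pi^2$. Inverting the Bott class and
then evaluating characters at $j$ gives a ring homomorphism
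$$\chi\colon ku^{\mathrm{even}}(\Lambda)\longrightarrow K^0(\Lambda)
\longrightarrow\Z[\sqrt{-1}]/(\pi^{2k}).$$
Up to units, $\chi$ takes the following values:
\begin{equation}
\label{eq:Values}
\beta\mapsto1,\qquad e(\lambda)\mapsto\pi,\qquad
e(\HH)\mapsto\pi^2,\qquad e(\tC)\mapsto\pi^2.
\end{equation}

Let $\Theta$ be the suspension of the Thom space of the bundle $r\tR$ over
$\Lambda$. Let $\theta\in\tku^{r+1}(\Theta)$ be the suspended Thom class, so
that $\tku^*(\Theta)$ is a free $ku^*(\Lambda)$-module generated by $\theta$.

\begin{lemma}
\label{lemma:Lens}
Let $x\in ku^{2p}(\Lambda)$, with $p\geq0$. If $x\,\theta$ lifts to $E_\ell$,
then $\chi(x)$ is divisible by $\pi^{p+\ell}$.
\end{lemma}

\begin{proof}
Consider the Atiyah--Hirzebruch spectral sequence computing the
$E_\ell$-cohomology of the finite complex $\Theta$. By
Lemma~\ref{lemma:Tower}(3), the groups of total degree $r+1+2p$ on its second
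page are
$$\tH^{r+1+2p+2i}(\Theta;\pi_{2i}E_\ell)\cong H^{2p+2i}(\Lambda;\Z),
\qquad i\geq0.$$
The group on the right is cyclic, generated by $c_1(\lambda)^{p+i}$. This
generator is the leading term of the class
$$(\phi_{\ell,i})_*\bigl(e(\lambda)^{p+i}\,\theta\bigr)
\in\widetilde E_\ell^{\,r+1+2p}(\Theta).$$
By induction on the filtration, these classes generate
$\widetilde E_\ell^{\,r+1+2p}(\Theta)$. Hence $x$ is an integral linear
combination of the elements
$$2^{\max(\ell-i,0)}\beta^i\,e(\lambda)^{p+i},\qquad i\geq0.$$
By Equation~\eqref{eq:Values}, the image of such an element under $\chi$ is
divisible by $\pi$ to the power $2\max(\ell-i,0)+p+i$. This exponent is at
least $p+\ell$.
\end{proof}

\medskip\noindent{\bf Proof of Proposition~\ref{prop:BU}.}
Write $S=S^{r\tR\oplus k\HH}$ and $S_0=S^{r\tR}$. Smashing the cofiber
sequence $S(k\HH)_+\to S^0\to S^{k\HH}$ with $S_0$ gives an equivalence
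$$S/S_0\simeq\Sigma\bigl(S(k\HH)_+\wedge S_0\bigr).$$
Under it, the coboundary map of the pair $(S,S_0)$ is, up to sign, the
suspension of the pull-back along the projection $S(k\HH)_+\wedge S_0\to S_0$.
The group $C_4$ acts freely on $S(k\HH)$, so the $C_4$-equivariant cohomology
of $S/S_0$, in any theory, is the cohomology of $\Theta$.

Since $f$ is standard on fixed points, it pulls $\tau_s$ back to
$e(\tC)^{b/2}\tau_r$. Therefore, pulling back by
$f\colon S/S_0\to\overline Z$ and restricting to $C_4$ carries $e(\HH)^ay$ to
$\pm x\,\theta$, where
$$x=e(\HH)^a\,e(\tC)^{b/2}\in ku^{4a+b}(\Lambda).$$

Take $\ell=b/2+1$ and $a=\lceil\delta/2\rceil+3t\ell$. By
Lemma~\ref{lemma:Lift}, the class $x\,\theta$ lifts to $E_\ell$. By
Lemma~\ref{lemma:Lens}, with $p=2a+b/2$, the element $\chi(x)$ is divisible
by $\pi^{2a+b+1}$. On the other hand, Equation~\eqref{eq:Values} shows that
$\chi(x)$ is a unit times $\pi^{2a+b}$. These two facts are compatible in
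$\Z[\sqrt{-1}]/(\pi^{2k})$ only if $2k\leq2a+b$. Finally,
$2a\leq\delta+1+3t(b+2)$.
\qed

\subsection{Spin fillings}

In four-dimensional terms, the proposition says the following.

\begin{lemma}
\label{lemma:Filling}
Let $W$, $Y$ and $\spinc$ be as in Theorem~\ref{thm:Input}, and suppose that
$U^t$ annihilates $\HFred(Y,\spinc)$, where $t\geq1$. Then
$$d(Y,\spinc)+\frac{\sigma(W)}{4}\geq-8t\,\bigl(b_2^+(W)+3\bigr).$$
\end{lemma}

\begin{proof}
Take the map $f$ of Theorem~\ref{thm:Input}. If $b_2^+(W)$ is odd, compose it
with the inclusion $Z\subset Z\wedge S^{\tR}$. If $r$ is odd, suspend both
its domain and its target by $\tR$. Proposition~\ref{prop:BU} now applies,
with $b\leq b_2^+(W)+1$, and gives
$$-\frac{d(Y,\spinc)}{2}-\frac{\sigma(W)}{8}=2k-\delta(Z)
\leq b_2^+(W)+2+3t\bigl(b_2^+(W)+3\bigr).$$
The right-hand side is at most $4t(b_2^+(W)+3)$.
\end{proof}

\section{Characteristic surfaces}
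\label{sec:Char}

In this section, $X$ is a closed, oriented, smooth four-manifold with
$H_1(X;\Z)=0$. An oriented surface in $X^\circ$ bounded by a knot determines
a class in $H_2(X;\Z)$, by capping it off with a Seifert surface in $B^4$.

\subsection{Disks}

For $n>0$, let $X_n(K)$ be the trace of $n$-surgery on $K$. Let $\spinc_0$ be
the $\SpinC$ structure on $S^3_n(K)$ which extends to one on $X_n(K)$ whose
first Chern class evaluates to $n$ on a generator of $H_2$. We use two
standard facts. First (see~\cite[Proposition~1.6]{NiWu}),
\begin{equation}
\label{eq:dSurgery}
d(S^3_n(K),\spinc_0)=\frac{n-1}{4}-2V_0(K).
\end{equation}
Second, if $n\geq2g(K)$, then $HF^-(S^3_n(K),\spinc_0)\cong H_*(A_0^-(K))$ by
the large surgery formula~\cite{OSKnots,Rasmussen}. In that case
$\HFred(S^3_n(K),\spinc_0)$ is annihilated by $U^{t(K)}$.

The second fact requires a large surgery coefficient. Blowing up would
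achieve this, but only by increasing the Betti numbers. We will use a single
disk bundle instead.

\medskip\noindent{\bf Proof of Theorem~\ref{intro:Disks}.}
Let $\alpha$ be the class of the disk. Choose $M\geq1$ so that $n=N+M$ is
positive and at least $2g(K)$. Let $P$ be the disk bundle over $S^2$ with
Euler number $M$, and let $S$ be its zero section. Thus
$\partial P=S^3_M(O)$, where $O$ is the unknot.

Form the interior connected sum $X\#P$, away from $B^4$ and the disk, and
tube the disk to $S$. The result is a disk bounded by $K$, in the class
$\alpha+[S]$, which has square $n$. A neighborhood of its union with $B^4$ is
a copy of $X_n(K)$. Let $W_0$ be the closure of the complement of this copy,
so that
$$\partial W_0=S^3_M(O)\sqcup-S^3_n(K).$$
Both boundary components are rational homology spheres. The Mayer--Vietoris
sequence shows that $b_1(W_0)=0$, and that the rational intersection form of
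$X\#P$ is the sum of that of $W_0$ and $\langle n\rangle$. Hence
$b_2^\pm(W_0)=b_2^\pm(X)$.

The class $\alpha+[S]$ is characteristic in $X\#P$, so its Poincar\'e dual is
the first Chern class of a $\SpinC$ structure $\mathfrak t$. This class is
supported in $X_n(K)$. Therefore $\mathfrak t|_{W_0}$ has vanishing first
Chern class, and is induced by a spin structure. Moreover,
$c_1(\mathfrak t)$ evaluates to $n$ on the generator of $H_2(X_n(K))$, and to
$M$ on $S$. So $\mathfrak t$ restricts to $\spinc_0$ on both $S^3_n(K)$ and
$S^3_M(O)$.

Reverse the orientation of $W_0$, and remove a neighborhood of an arc joining
its two boundary components. We obtain a spin four-manifold $W$ with
$$b_1(W)=0,\qquad b_2^+(W)=b_2^-(X),\qquad\sigma(W)=-\sigma(X),$$
whose boundary is $Y=S^3_n(K)\#-S^3_M(O)$, with the $\SpinC$ structure
$\spinc=\spinc_0\#\spinc_0$. The second summand is a lens space, so the
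K\"unneth formula shows that $U^{t(K)}$ annihilates $\HFred(Y,\spinc)$.
Correction terms are additive and change sign with the
orientation~\cite{OSGraded}, so Equation~\eqref{eq:dSurgery} gives
$$d(Y,\spinc)=\frac{n-1}{4}-2V_0(K)-\frac{M-1}{4}=\frac N4-2V_0(K).$$
Lemma~\ref{lemma:Filling} now reads
$$\frac{N-\sigma(X)}{4}-2V_0(K)\geq-8\,t(K)\bigl(b_2^-(X)+3\bigr),$$
which is the stated inequality.
\qed

\subsection{Surfaces of positive genus}

Following Freedman and Kirby~\cite{FK}, we can trade the genus of a
characteristic surface for second homology in the ambient manifold. Let $T$
denote the right-handed trefoil.

\begin{lemma}
\label{lemma:Compress}
Suppose that $K$ bounds a connected, oriented surface $\Sigma\subset X^\circ$
of genus $h$, whose class is characteristic and has square $N$. Then there is
a closed four-manifold $X'$ with
$$H_1(X';\Z)=0,\qquad\sigma(X')=\sigma(X),\qquad
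b_2^-(X')\leq b_2^-(X)+h+1,$$
such that one of $K$ and $K\#T$ bounds a disk in $(X')^\circ$ whose class is
characteristic and has square $N$.
\end{lemma}

\begin{proof}
The complement $X^\circ-\Sigma$ has a spin structure which does not extend
over a normal disk of $\Sigma$. Given an embedded circle
$\gamma\subset\Sigma$, choose a nowhere vanishing normal vector field to
$\Sigma$ along $\gamma$, and use it to push $\gamma$ off to a circle
$\gamma'$. This vector field and the normal to $\gamma$ in $\Sigma$ determine
a framing of $\gamma'$. Set $q(\gamma)=0$ if the spin structure extends over
the surgery on $\gamma'$ with this framing, and $q(\gamma)=1$ otherwise. This
is the Freedman--Kirby quadratic refinement of the intersection form on
$H_1(\Sigma;\Z/2\Z)$. The relative Rochlin theorem~\cite[Theorem~2]{Klug}
states that
$$\Arf(q)\equiv\Arf(K)+\frac{N-\sigma(X)}{8}\pmod2.$$
If $\Arf(q)=1$, replace $\Sigma$ by its boundary connected sum with a genus
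one Seifert surface for $T$. This replaces $K$ by $K\#T$, and does not change
the homology class. We may thus assume that $\Arf(q)=0$, and that $\Sigma$
has genus $h'\leq h+1$.

There are now disjoint, homologically independent circles
$\gamma_1,\dots,\gamma_{h'}$ in $\Sigma$ with $q(\gamma_i)=0$. Let $X'$ be
obtained from $X$ by the surgeries on $\gamma_1',\dots,\gamma_{h'}'$. Each
surgery preserves the signature and the vanishing of $H_1$, and raises
$b_2^\pm$ by one. The spin structure extends over the complement of $\Sigma$
in $(X')^\circ$, and still does not extend over a normal disk, so $\Sigma$ is
characteristic in $X'$. Its square is unchanged.

In $X'$, the $\gamma_i$ bound disjoint embedded disks whose interiors miss
$\Sigma$. By the choice of framings, the normal to $\gamma_i$ in $\Sigma$
extends to a nowhere vanishing normal field on the corresponding disk.
Compressing $\Sigma$ along these disks gives the required disk.
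\end{proof}

\section{Slice links}
\label{sec:Links}

We first check that the knots $D_p$ have the two properties promised in the
introduction, and then prove Theorem~\ref{intro:Main} and its corollary.

\subsection{Sums of Whitehead doubles}

\begin{lemma}
\label{lemma:Doubles}
There is an integer $t_0\geq1$ such that, for all $p\geq1$ and for $J$ equal
to either $D_p$ or $D_p\#T$, we have $V_0(J)\geq p/2$ and $t(J)\leq t_0$.
\end{lemma}

\begin{proof}
Hedden, Kim and Livingston~\cite[Proposition~6.1]{HKL} show that there is a
filtered chain homotopy equivalence
$$\CFK(D)\simeq\CFK(T)\oplus A,$$
where $A$ is acyclic. As $A$ is a finitely generated free complex over
$\F[U,U^{-1}]$, it has an $\F[U,U^{-1}]$-linear contraction $H$. Choose
$t_0\geq1$ so large that $U^{t_0}H$ respects both filtrations. Then, for any
doubly filtered complex $C$, the map $U^{t_0}H\otimes1$ is a filtered
null-homotopy of multiplication by $U^{t_0}$ on $A\otimes C$. In particular,
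$U^{t_0}$ annihilates the homology of the subcomplex $\{i\leq0,\ j\leq0\}$ of
$A\otimes C$.

By the K\"unneth formula~\cite{OSKnots}, $\CFK(J)$ is equivalent to the
direct sum of $\CFK(\#^{p'}T)$, where $p'\in\{p,p+1\}$, and of complexes of
the form $A\otimes C$. The knot $\#^{p'}T$ is alternating, with $\tau=p'$. By
Petkova's description of the complexes of thin knots~\cite{Petkova}, its
complex is the direct sum of the staircase complex of the torus knot
$T_{2,2p'+1}$ and of square complexes whose arrows have length one.
Multiplication by $U$ on such a square is filtered null-homotopic. The
staircase contributes to $H_*(A_0^-(J))$ a single copy of $\F[U]$, generated
in degree $-2\lceil p'/2\rceil$.

It follows that $V_0(J)=\lceil p'/2\rceil$, and that $U^{t_0}$ annihilates
the torsion in $H_*(A_0^-(J))$.
\end{proof}

\begin{prop}
\label{prop:Even}
Let $X$ be a closed, smooth, spin four-manifold with $H_1(X;\Z)=0$. If $D_p$
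bounds a connected, oriented surface of genus $h$ in $X^\circ$ whose class is
divisible by two, then
$$p\leq9t_0\bigl(b_2(X)+h+4\bigr).$$
\end{prop}

\begin{proof}
Let $N$ be the square of the class. The knot $D_p$ has signature zero. The
inequality of Viro and Gilmer for surfaces in classes divisible by two
(\cite{Viro,Gilmer}; see also~\cite{MMP}) therefore gives
$$\Bigl|\frac N2-\sigma(X)\Bigr|\leq b_2(X)+2h.$$
In particular, $N-\sigma(X)\leq3b_2(X)+4h$.

Since $X$ is spin, the class is characteristic. Apply
Lemma~\ref{lemma:Compress}, and then apply Theorem~\ref{intro:Disks} to the
resulting disk. In view of Lemma~\ref{lemma:Doubles}, we get
$$\frac p2\leq\frac{3b_2(X)+4h}{8}+4t_0\bigl(b_2(X)+h+4\bigr).$$
Hence $p\leq b_2(X)+h+8t_0(b_2(X)+h+4)$, and the proposition follows.
\end{proof}

\subsection{The genus bound}

\medskip\noindent{\bf Proof of Theorem~\ref{intro:Main}.}
Orient the components $K_1,\dots,K_n$ of $L$. For each non-empty subset
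$I\subset\{1,\dots,n\}$, choose $|I|-1$ orientation-compatible bands which
join the components indexed by $I$ into a knot $K_I$. Let $g_0$ be the
largest Seifert genus of the knots $K_I$; it depends only on $L$ and these
choices. We tie the copies of $D_m$ into $L$ inside small balls disjoint from
the bands. The same bands then join the corresponding components of $L(m)$
into the knot $K_I\#D_{|I|m}$.

Suppose that the components of $L(m)$ bound disjoint surfaces
$\Sigma_1,\dots,\Sigma_n$ in $X^\circ$, of total genus $h$. Let $\alpha_i$ be
the class of $\Sigma_i$. The surfaces are disjoint and $X$ is spin, so
$$\alpha_i\cdot\alpha_j\equiv\mathrm{lk}(K_i,K_j)\quad(i\neq j),\qquad
\alpha_i\cdot\alpha_i\equiv0\pmod2.$$

We claim that the $\alpha_i$ are linearly dependent modulo two. Suppose not.
Then they span an $n$-dimensional subspace $B\subset H_2(X;\Z/2\Z)$, on which
the intersection form has rank $\rho(L)$. The form on $H_2(X;\Z/2\Z)$ is
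non-degenerate, and this space has dimension $b_2(X)$. Hence
$$n-\rho(L)=\dim(B\cap B^\perp)\leq\dim B^\perp=b_2(X)-n.$$
This contradicts the hypothesis that $b_2(X)<2n-\rho(L)$.

So there is a non-empty set $I$ for which $\alpha=\sum_{i\in I}\alpha_i$ is
divisible by two. Put $p=|I|m$. Discard the surfaces not indexed by $I$, and
join the others along the chosen bands. This gives a connected surface of
genus at most $h$, in the class $\alpha$, bounded by $K_I\#D_p$. Attach to it
a cobordism in $S^3\times[0,1]$, of genus at most $g_0$, from $K_I\#D_p$ to
$D_p$. We find that $D_p$ bounds a surface of genus at most $h+g_0$ in the
class $\alpha$. By Proposition~\ref{prop:Even},
$$m\leq p\leq9t_0\bigl(b_2(X)+h+g_0+4\bigr).$$
Since $b_2(X)<2n$, the theorem holds with $c=1/(9t_0)$ and $C_L=2n+g_0+4$.
\qed

\subsection{Sharpness}

\medskip\noindent{\bf Proof of Corollary~\ref{intro:Sharp}.}
Let $X=\#^k(S^2\times S^2)$, and let $L$ be the unlink with $k+1$ components.
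Then $\rho(L)=0$ and $b_2(X)=2k<2(k+1)$. The links $L(m)$ are topologically
slice in $B^4$, and $g_X(L(m))$ tends to infinity with $m$, by
Theorem~\ref{intro:Main}.

It remains to recall Norman's argument~\cite{Norman} that a link with
$n\leq k$ components is slice in $X$. Its components bound generically
immersed disks $\Delta_1,\dots,\Delta_n$ in a collar of $\partial X^\circ$.
Let $A_i$ and $B_i$ be the two factor spheres in the $i$th summand of $X$,
and tube $\Delta_i$ to $B_i$. The sphere $A_i$ has trivial normal bundle, and
it now meets the union of the disks in a single point, which lies on
$\Delta_i$.

Assign to each double point one of its two sheets, lying on $\Delta_i$ say,
and a parallel copy of $A_i$ of its own. Choose an arc in $\Delta_i$ running
from the double point, along the assigned sheet, to the point where
$\Delta_i$ meets this copy. The arcs can be taken to be disjoint. Tube the
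other sheet to the copy of $A_i$ along the arc. This removes all the double
points, and leaves disjoint embedded disks.
\qed

\end{document}
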